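# Five-connected locally planar graphs are Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every closed surface there is a constant $r$ such that every 5-connected graph embedded in that surface with face-width at least $r$ is Hamiltonian. For general surfaces this was known only for triangulations (Yu, 1997). The result follows from a theorem with no connectivity hypothesis: every graph of large face-width has a long cycle $C$ such that each component of $G-V(C)$ has at most four neighbours.

## 1. Introduction

Graphs are finite and simple, and surfaces are connected. Let $G$ be embedded in a closed surface $\Sigma$ other than the sphere. Its *face-width* (or representativity) $\mathrm{fw}(G)$ is the least number of times a noncontractible closed curve meets $G$.

### Previous results

Every 4-connected graph in the plane (Tutte [13]) or the projective plane (Thomas and Yu [8]) is Hamiltonian. So is every 5-connected graph in the torus (Thomas and Yu [9]) and every 5-connected triangulation of the Klein bottle (Brunet, Nakamoto and Negami [3]).

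For an arbitrary fixed surface and sufficiently large face-width, the best results I know are the following.

- Every 5-connected **triangulation** is Hamiltonian. This was conjectured by Thomassen [12] and proved by Yu [14]. Kawarabayashi [6] showed that such triangulations are Hamiltonian-connected.
- Every 4-connected graph $G$ can be covered by two cycles, each of length at least $(1-\varepsilon)|V(G)|$, where the required face-width also depends on $\varepsilon$ (Böhme, Mohar and Thomassen [2]).

To my knowledge, it has remained open whether Yu's theorem holds for graphs that are not triangulations. See [4] for background. We prove that it does.

### New results

**Theorem 1.** For every closed surface $\Sigma$ other than the sphere, orientable or not, there is an integer $r(\Sigma)$ such that every 5-connected graph embedded in $\Sigma$ with face-width at least $r(\Sigma)$ is Hamiltonian.

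**Theorem 2.** For every such $\Sigma$ there is an integer $r(\Sigma)$ with the following property. Every graph $G$ embedded in $\Sigma$ with $\mathrm{fw}(G)\ge r(\Sigma)$ has a cycle $C$ of length at least $\mathrm{fw}(G)$ such that every component of $G-V(C)$ has at most four neighbours on $C$.

Theorem 2 implies Theorem 1. If $r(\Sigma)\ge5$, the neighbours of a component of $G-V(C)$ would form a vertex cut of size at most four.

It is known that 5-connectivity cannot be weakened to 4-connectivity when $\chi(\Sigma)<0$. Insert a vertex into each face of a quadrangulation of large face-width, joined to the four corners. The result is 4-connected, but the new vertices are independent and outnumber the old ones. It is also known that $r$ must depend on $\Sigma$ [1]. Our proof uses a compactness argument, and we give no explicit value of $r(\Sigma)$.

### Method

In outline, our proof resembles the scheme that Fabrici, Harant, Madaras, Mohr, Soták and Zamfirescu [5] used for 1-planar graphs:

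1. Make the graph planar by local changes that preserve the relevant connectivity.
2. Force a cycle of the planar graph to pass correctly through each changed place.
3. Undo the changes.

They replace crossings by vertices, and they force the cycle at up to three crossings. We split the vertices along a graph that cuts $\Sigma$ into a disc, and we must force the cycle through an unbounded number of split vertices. Section 2 supplies the planar theorem that allows this, Section 3 chooses the cut, and Section 4 prescribes the route.

Passing uncovered pieces from one Tutte path to the next, and cutting along shortest curves, are ideas from [9, 10, 11, 12, 14]. Step 1 of Section 2 reproves the disc linkage theorem of Robertson and Seymour [7] with some extra information. Apart from elementary surface topology, we use only the following result.

**Thomassen's path theorem [11].** Let $B$ be a 2-connected plane graph with outer cycle $C$. Let $u,v$ be distinct vertices of $C$, and let $a$ be an edge of $C$. Then $B$ has a $u$–$v$ path $P$ through $a$ such that every component of $B-V(P)$ has at most three neighbours on $P$, and at most two if the component meets $C$.

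## 2. A theorem on paths in a disc

Let $H$ be a graph drawn without crossings in the interior of a closed disc $\Delta$, together with some *legs*. A leg is an arc from a vertex of $H$ to $\partial\Delta$ that is otherwise disjoint from $H$ and from the other legs. A vertex may have several legs.

The ends of the legs divide $\partial\Delta$ into open intervals, called *gaps*. A *face* is a component of the complement in $\Delta$ of the drawing, legs included.

A *curve* may meet the drawing only in vertices, and its *length* is the number of times it passes through a vertex. For gaps $x,y$, let $d(x,y)$ be the least length of a curve from $x$ to $y$. This function satisfies the triangle inequality.

Let $\mathcal M$ be a noncrossing partition of the legs into pairs. An *$\mathcal M$-linkage* is a family of vertex-disjoint paths of $H$, one for each pair, joining the vertices of its two legs. Paths with one vertex are allowed.

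Draw the pairs as disjoint chords of a disc. They divide it into *regions*. Let $s(x,y)$ be the number of chords separating the gaps $x$ and $y$. If a chord borders a given region, its other side is said to be *beyond* it.

**Proposition 3.** Suppose that $\mathcal M\neq\emptyset$ and that the following hold.

1. $d(x,y)\ge s(x,y)$ for all gaps $x,y$.
2. If two chords border the same region and are not consecutive around it, then $d(x,y)\ge s(x,y)+3$ for every gap $x$ beyond the first and every gap $y$ beyond the second.

Then there is an $\mathcal M$-linkage $\mathcal P$ such that every component of $H-V(\mathcal P)$ has at most four neighbours.

We first record a planarity fact. Let $\mathcal P$ be a linkage, and let $A\subseteq V(H)\setminus V(\mathcal P)$ induce a connected graph. Take a thin neighbourhood of $H[A]$ and fill its holes. The resulting disc is disjoint from $\mathcal P$, because every path is joined to $\partial\Delta$ by its legs. Its boundary therefore gives a cyclic order on the edges from $A$ to $\mathcal P$.

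**Lemma 4.** Let $W$ be a single vertex of $\mathcal P$ or a whole path of $\mathcal P$. The edges from $A$ to $W$ are consecutive in this cyclic order.

*Proof.* Otherwise a cycle in $H[A\cup V(W)]$ separates two vertices of $\mathcal P$ outside $W$. But each such vertex is joined to $\partial\Delta$, avoiding $A\cup V(W)$, along its own path and one of its legs. ∎

**Proof of Proposition 3.** Some pair $e_0$ consists of two consecutive legs. Fix a gap $x_\infty$ between them.

The side of a chord containing $x_\infty$ is *above* it, and the other side is *below* it. We use the same words for a path extended by its two legs. Nesting makes $\mathcal M$ a tree with root $e_0$, and the children of each pair are ordered from left to right.

For a gap $x$ below $e$, let $h_e(x)$ count the pairs $f$, equal to or below $e$, that have $x$ below them. If $e,f$ are incomparable, $x$ is below $e$, and $y$ is below $f$, then

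$$s(x,y)\ge h_e(x)+h_f(y),\quad\text{with equality if $e,f$ are siblings.}\tag{1}$$

**Step 1: an initial linkage.** Let $U_e$ be the set of faces that can be reached from some gap $x$ below $e$ by a curve of length at most $h_e(x)-1$. Every gap below $e$ lies in a face of $U_e$. By hypothesis 1, no gap above $e$ does.

Consider the edges and legs that have a face of $U_e$ on exactly one side. Every vertex meets an even number of them, and the only legs among them are the two legs of $e$. They therefore contain a path $L_e$ joining these legs. Every vertex of $L_e$ is incident with a face in $U_e$ and with a face outside $U_e$.

These paths are disjoint. If $f$ is below $e$, then $h_e(x)\ge h_f(x)+1$ for all $x$ below $f$. Hence every face at a vertex of $L_f$ belongs to $U_e$, so that vertex is not on $L_e$. If $e,f$ are incomparable, a common vertex would give gaps $x,y$ below them with $d(x,y)\le h_e(x)+h_f(y)-1$, contrary to (1) and hypothesis 1.

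Each edge of $L_e$ can be approached from some gap $x$ below $e$ by a curve of length at most $h_e(x)-1$. That curve must meet the $h_e(x)-1$ disjoint paths $L_f$ separating $x$ from $L_e$, so it meets nothing else. Thus:

> $(\ast)$ Each edge of $L_e$ can be reached from $\partial\Delta$, on its lower side, by a curve whose interior meets only paths $L_f$ with $f$ below $e$.

**Step 2: the invariant.** We replace the paths $L_e$ one at a time, treating parents before their children. A replaced path is called *finished*. Let $\mathcal P$ be the current linkage.

The *contacts* of a component $X$ of $H-V(\mathcal P)$ are its neighbours on finished paths, together with the unfinished paths adjacent to it. An unfinished path counts as one contact, however many neighbours of $X$ it contains. We maintain:

> **(I)** Every component of $H-V(\mathcal P)$ that is not below an unfinished path has at most four contacts.

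Initially such a component has no contact other than $L_{e_0}$. When all paths are finished, (I) is the desired conclusion.

**Step 3: replacing a path.** Let $L=L_e$ be the next path. Let $F$ be the subgraph induced by $L$ and all components of $H-V(\mathcal P)$ adjacent to $L$. An *exit* is an edge from $F$ to another path of $\mathcal P$. Every component adjacent to $L$ and above it is covered by (I), so it has at most three contacts other than $L$.

The blocks of $F$ that contain edges of $L$ form a chain. Let $N$ be their union, with $N=L$ if $L$ is a single vertex. We call the components of $F-V(N)$ *pendant pieces*. Each has exactly one neighbour in $N$.

Keep every block of the chain that is a single edge. Let $B$ be any other block of the chain, let $C$ be its outer cycle, and let $u,v$ be the ends of the path $L\cap B$. By $(\ast)$, $L\cap B$ lies on $C$, and the inside of $C$ is on its upper side. Let $Q$ be the other $u$–$v$ path of $C$. Its inner vertices, if any, lie above $L$, in a single component of $H-V(\mathcal P)$. All other paths of $\mathcal P$ lie outside $C$, and hence so do all exits.

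Suppose that $Q$ has inner vertices. Let $A$ consist of these vertices and the pendant pieces attached to them. The *foot* of an exit from $A$ is the vertex of $Q$ at which it starts, or at which its pendant piece is attached. Around $A$, these exits occur between the first and last edges of $Q$, in the order of their feet. They lead to at most three contacts, and by Lemma 4 the exits leading to any one contact are consecutive.

If there are three contacts, let $z$ be the foot of an exit to the middle one. Otherwise let $z$ be any inner vertex of $Q$. In either case:

> $(\ast\ast)$ The exits from $A$ with feet strictly before $z$ lead to at most two contacts. The same holds for those with feet strictly after $z$.

Apply Thomassen's theorem to obtain a $u$–$v$ path $P_B$ in $B$ through an edge of $Q$ incident with $z$. If $Q$ is a single edge, apply it with any edge of $C$. Concatenating along the chain gives a path $P$ with the same ends as $L$. Replace $L$ by $P$ and declare $P$ finished.

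**Step 4: the remaining components.** Call a component of the complement of the new linkage *low* if it has at most two neighbours on $P$ and all its other neighbours lie on paths $L_f$ with $f$ a child of $e$. We show that every component covered by (I) is low or has at most four contacts. There are three kinds.

*(a) An old component not adjacent to $L$.* Its contacts are unchanged. If it was not covered by (I) before but is now, it lies between $L$ and the paths of the children of $e$. It is then low.

*(b) A pendant piece attached to a vertex of $P$.* If it is above $L$, it has at most $1+3$ contacts. If it is below $L$, it is low.

*(c) A component $Y$ of some $B-V(P_B)$, together with the pendant pieces attached to $Y$.* Its neighbours on $P$ are those of $Y$.

If $Y$ misses $C$, the whole component lies inside $C$. It then has no exits and at most three neighbours.

If $Y$ meets $C$, it has at most two neighbours on $P$. When $z$ is defined, the vertices $u,z,v$ of $P_B$ divide $C$ into three arcs. Each arc met by $Y$ contains two neighbours of $Y$ on $P_B$, and two arcs share only one vertex. So $Y$ meets only one arc. When $Q$ is a single edge, $Y$ meets $C$ only in $L\cap B$.

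If the arc met by $Y$ is part of $Q$, then $(\ast\ast)$ gives at most $2+2$ contacts. If the arc is $L\cap B$, every exit of the component lies below $L$, and the component is low.

**Step 5: low components.** It remains to show that a low component $X$ is adjacent to the paths of at most two children of $e$. Suppose it is adjacent to at least three.

By Lemma 4, these children occur in a cyclic order around $X$, each occupying one interval of edges. The left-to-right order of the children is linear, so two children $f,g$ that are successive around $X$ are not consecutive from left to right. They are then not consecutive around the region just below $e$.

Between their two intervals there are only edges to $P$, and these end in at most two vertices. Follow the outside of $X$, passing through these vertices instead of crossing their edges. This gives a curve from a vertex of $L_f$ to a vertex of $L_g$ with at most two other vertices on it.

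The ends of this curve are incident with faces of $U_f$ and $U_g$. Hence there are gaps $x$ below $f$ and $y$ below $g$ with

$$d(x,y)\le (h_f(x)-1)+4+(h_g(y)-1)=s(x,y)+2.$$

This contradicts hypothesis 2. Thus (I) is preserved. ∎

## 3. Cutting the surface

Suppose that Theorem 2 fails for $\Sigma$. Then there are counterexamples $G_n$ with $\mathrm{fw}(G_n)\to\infty$. From now on we suppress $n$, pass to subsequences when convenient, and take $n$ sufficiently large. *Bounded* means bounded independently of $n$.

### Cut systems

A *cut system* consists of two objects.

- A graph $G^*$ in $\Sigma$ with a forest of *special edges*, whose contraction gives the embedded graph $G$.
- A finite topological graph $\Gamma\subset\Sigma$ with no points of degree at most one, such that $\Sigma\setminus\Gamma$ is connected. It crosses each special edge exactly once and is otherwise disjoint from $G^*$.

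Let $S$ be the compact surface obtained by cutting along $\Gamma$. It contains the graph $H$ obtained from $G^*$ by deleting the special edges. The two halves of each special edge become legs.

Curves in $S$ and their lengths are defined as in Section 2. The length of a path in $\Gamma$ is the number of special edges it crosses. The length of a segment of $\partial S$ is the number of legs ending on it. Contracting the special edges and using $\mathrm{fw}(G)\to\infty$ gives:

> **(F)** A closed curve in $\Sigma$ made of curves of $S$ and paths of $\Gamma$, of bounded total length, is contractible.

An *arc* of $S$ is a curve with both ends on $\partial S$. The ends may coincide. An arc or closed curve is *essential* if its class in
$$H_1(S,\partial S;\mathbb Z_2)\cong H_1(\Sigma,\Gamma;\mathbb Z_2)$$
is nonzero. Essential curves exist unless $S$ is a disc, since crossings with edges or legs can be slid to vertices. A simple essential curve does not separate $S$.

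We *add* an essential curve $\alpha$ to the system as follows. Enlarge the vertices to small discs and put $\alpha$ in general position. Remove its self-crossings one at a time, each by the smoothing that leaves a single curve. This preserves its ends, its class, and its number of passages through the discs.

Now $\alpha$ meets each vertex disc in disjoint chords. Replace that vertex by the tree having one node in each piece of the disc and one new special edge across each chord. Then add $\alpha$ to $\Gamma$.

The result is a cut system in which $\alpha$ has its original length. Contracting the new special edges turns any curve of the new cut surface into a curve of $S$ of the same length.

### Junctions

We start from $G^*=G$ and $\Gamma=\emptyset$. Arcs will be allowed to end only at designated places.

A *junction* is a short subarc of an added curve that crosses exactly one special edge. Its ends are named $c^+$ and $c^-$, and its two sides are named $+$ and $-$. A later arc may end at $c^+$ from the $+$ side, or at $c^-$ from the $-$ side. Such an end is an *arm* of the junction.

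The *corners* are the points of $\partial S$ lying over some $c^+$ on the $+$ side, or over some $c^-$ on the $-$ side. Thus $q$ arms at $c^+$ give $q+1$ corners there, also when $q=0$. The *branches* are the components of $\Gamma$ minus the junctions.

We maintain two properties.

- **(A)** The numbers of junctions and branches are bounded. Every branch is an open subarc of an added curve, and its length tends to infinity.
- **(B)** For every $k$ there is a constant $k'$ such that, if two points of $\partial S$ are joined by a curve of length at most $k$, their images are joined by a path in $\Gamma$ of length at most $k'$.

**Lemma 5.** There is a cut system satisfying (A) and (B) in which $S$ is a disc. Each added closed curve was a shortest essential closed curve when added. Each added arc was a shortest essential arc with its given ends.

*Proof.* Suppose that (A) and (B) hold and that $S$ is not a disc. Let $\lambda$ be the least length of an essential arc or closed curve. By (B), a bounded arc can be closed up by a bounded path in $\Gamma$. So (F) gives $\lambda\to\infty$. After passing to a subsequence, one of two cases holds.

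*Case 1: there is an essential arc of length $\lambda+O(1)$.* Treat its two ends in turn. We may assume that the distance in $\Gamma$ from the end to the nearest junction is either bounded or tends to infinity. In the latter situation, create a junction at a special edge next to the end, which preserves (A).

In either situation a bounded segment of $\partial S$ leads from the end to a corner. Extend the arc alongside this segment, passing through the vertices of its legs.

We obtain an essential arc between corners of length $\lambda+O(1)$. Let $\alpha$ be a shortest essential arc with these ends, and add it.

*Case 2: there is no essential arc, or the least length of one exceeds $\lambda$ by an amount tending to infinity.* Add an essential closed curve $\alpha$ of length $\lambda$, and create one junction on it.

In both cases (A) is preserved and $|\alpha|=\lambda+O(1)$.

To check (B), let $\sigma$ be a curve of length at most $k$ between boundary points $x,y$ of the new cut surface. Regard it as a curve of $S$ with ends on $\partial S\cup\alpha$. All bounds below are uniform in $\sigma$. If both ends are on $\partial S$, the old property (B) applies.

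Suppose that $x\in\alpha$ and $y\in\partial S$. If $\alpha$ were closed, following $\sigma$ from $y$, going around $\alpha$, and returning along $\sigma$ would give an essential arc of length at most $\lambda+2k$. Case 2 excludes this. So $\alpha$ is an arc, which $x$ divides into $\alpha_1$ and $\alpha_2$.

The classes of $\alpha_1\cup\sigma$ and $\alpha_2\cup\sigma$ sum to that of $\alpha$, so one of them is essential, say the first. Then $|\alpha_1|\ge\lambda-k$, and $\alpha_2$ is bounded. The old property (B), applied to $\alpha_2\cup\sigma$, gives a bounded path in $\Gamma$. Together with $\alpha_2$ it joins $x$ to $y$.

Finally suppose that $x,y\in\alpha$. Let $\tau$ be a subarc of $\alpha$ between them. One of $(\alpha\setminus\tau)\cup\sigma$ and $\tau\cup\sigma$ is essential, so $\tau$ or $\alpha\setminus\tau$ has bounded length. This suffices unless $\alpha$ is an arc and $\alpha\setminus\tau$ is bounded. In that case $(\alpha\setminus\tau)\cup\sigma$ is a bounded arc between the ends of $\alpha$. The old property (B) joins these ends by a bounded path in $\Gamma$, which together with $\alpha\setminus\tau$ joins $x$ to $y$.

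Cutting along an arc increases $\chi(S)$ by one. Cutting along a nonseparating closed curve preserves $\chi(S)$ and decreases the Euler genus. No step increases the Euler genus. So we reach a disc after a bounded number of steps. ∎

### Distances in the disc

Write $\Delta$ for the final disc. A gap containing a corner is also called a corner. The boundary segment between consecutive corners runs along a whole branch, so its length tends to infinity.

**Lemma 6.**

(a) If a bounded segment $\tau$ of $\partial\Delta$ joins gaps $x,y$, and none of its intermediate gaps is a corner, then $d(x,y)=|\tau|$.

(b) For every $k$ there is a constant $M(k)$ such that gaps $x,y$ with $d(x,y)\le k$ are joined by a segment of $\partial\Delta$ of length at most $M(k)$.

*Proof.* (a) Passing through the vertices of the legs gives $d(x,y)\le|\tau|$. After trimming its ends within $x$ and $y$, the segment $\tau$ runs along a single added curve $\alpha$.

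Suppose that a curve $\sigma$ with the same ends were shorter. By (F), $\sigma\cup\tau$ is contractible in $\Sigma$. Return to the stage at which $\alpha$ was chosen, by contracting the special edges created since. Replacing $\tau$ by $\sigma$ shortens $\alpha$ and preserves its class and its ends, if it has any. This contradicts Lemma 5.

(b) Join $x$ to $y$ by a simple curve $\sigma$ of length at most $k$, with interior in the interior of $\Delta$, whose ends have distinct images in $\Gamma$. By (B), these images are joined by a bounded simple path $\tau$ in $\Gamma$. By (F), the simple closed curve $\sigma\cup\tau$ bounds a closed disc $D\subset\Sigma$.

The graph $\Gamma\cap D$ contains no cycle, since $\Sigma\setminus\Gamma$ is connected. Its only possible points of degree at most one are the ends of $\tau$. Hence $\Gamma\cap D=\tau$. So $D$ lifts to $\Delta$, and $\tau$ lifts to a segment of $\partial\Delta$ from $x$ to $y$ of the same length. ∎

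## 4. Pairing the legs

Let $b$ be a constant bounding the number of branches. Fix the constants

$$K=b+7,\qquad R=M(3K+4)+K+2.$$

We construct a noncrossing pairing $\mathcal M$ of the legs. To track connectivity, we use an *auxiliary graph* on the legs. Two legs are joined in it if they are halves of the same special edge, or if they have been paired. We want this graph to become one cycle.

### Rainbows and spirals

A *rainbow* of radius $\rho$ consists of $2\rho$ consecutive legs on $\partial\Delta$, with the first paired to the last, the second to the second last, and so on. Its *centre* is the gap in its middle.

A *spiral* of size $k$ uses $2k$ consecutive special edges along an added curve. Number them $1,\dots,2k$ and name the two sides $+$ and $-$, so that edge $i$ has legs $i^+$ and $i^-$. Pair

$$i^+\ \text{with}\ (2k+1-i)^+\quad(1\le i\le k),\qquad i^-\ \text{with}\ (2k-1-i)^-\quad(1\le i\le k-1).$$

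This gives rainbows of radii $k$ and $k-1$. The two unpaired legs $(2k-1)^-$ and $(2k)^-$ form a *double port*. In the auxiliary graph they are the ends of one path, which traverses all the special edges of the spiral in the order

$$2k,\ 1,\ 2k-2,\ 3,\ \dots,\ 2,\ 2k-1.$$

**At each junction,** place a spiral of size $R$, using the sides of the junction. Number its edges so that $c^-$ lies between edges $R-1$ and $R$, and $c^+$ lies between edges $R$ and $R+1$.

If the junction has arms, use a rainbow of radius $R$ at every corner over $c^+$, and one of radius $R-1$ at every corner over $c^-$. This uses both legs of each of the first $R$, respectively $R-1$, special edges on every arm.

The $j$-th leg before $c^+$ is still connected to the $j$-th leg after $c^+$, now by way of the $j$-th special edge of each arm there. The same holds at $c^-$. So all the legs used at the junction again form one auxiliary path between the legs of a double port.

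**On each branch,** the unused special edges form a run whose length tends to infinity. Every sufficiently large integer is a sum of terms $K+1$ and $K+2$. We can therefore divide the run into at least two spirals of sizes $K+1$ or $K+2$, with one edge left over if its length is odd.

Choose a place between two of these spirals, and put the leftover edge there if there is one. Each of its two legs is a *single port*.

Number each spiral so that its double port is at the end away from the chosen place. If an outermost spiral meets the double port of a junction spiral, put its own double port on the opposite side of the branch.

The boundary of $\Delta$ now carries rainbows $I_1,\dots,I_m$ in cyclic order, where $m\ge4$. Between two consecutive rainbows there is nothing, one single port, or one double port. Let $c_i$ and $\rho_i$ be the centre and radius of $I_i$. Every corner is a centre, and its radius is $R-1$ or $R$. All other radii lie between $K$ and $K+2$.

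### Pairing the ports

List the port legs in clockwise order. Pair the first leg of each double port with the port leg immediately preceding it.

If there are no single ports, the auxiliary graph is now one cycle. Otherwise it is a union of at most $b$ paths, one for each leftover edge. While at least two paths remain, some two cyclically consecutive unpaired legs belong to different paths. Pair them. When one path remains, pair its ends.

The resulting pairing $\mathcal M$ is noncrossing, and its auxiliary graph is one cycle. It has two further properties.

- **(P1)** The two legs of a double port are not paired with each other.
- **(P2)** At most $b+2$ pairs of port legs separate any two gaps.

For (P2), the pairs made first join consecutive port legs, so at most two of them separate two given gaps. At most $b$ pairs are made afterwards.

### Checking the hypotheses

**Lemma 7.** If $I_i$ and $I_j$ are distinct and not consecutive, then $d(c_i,c_j)\ge\rho_i+\rho_j+K$.

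*Proof.* Suppose not, and let $\tau$ be a shortest boundary segment from $c_i$ to $c_j$. It is bounded, by Lemma 6(b), and it contains a whole third rainbow. If no intermediate gap is a corner, Lemma 6(a) gives $d(c_i,c_j)=|\tau|\ge\rho_i+\rho_j+2K$, a contradiction.

So $\tau$ has an intermediate corner and contains the whole rainbow at that corner. Hence $|\tau|\ge2(R-1)>M(3K+4)$. A bounded segment contains at most one corner, so neither $c_i$ nor $c_j$ is a corner. Then $d(c_i,c_j)<2(K+2)+K=3K+4$, contradicting Lemma 6(b). ∎

**Lemma 8.** The pairing $\mathcal M$ satisfies both hypotheses of Proposition 3.

*Proof.* Say that a gap *belongs* to $I_i$ if it is next to a leg of $I_i$, or if it is the middle gap of a double port next to $I_i$. A middle gap belongs to two rainbows, and every other gap belongs to at least one.

If $x$ belongs to $I_i$, let $t\le\rho_i+1$ be the number of legs between $c_i$ and $x$. Lemma 6(a) gives $d(c_i,x)=t$. Exactly $\max(\rho_i-t,0)$ pairs of $I_i$ enclose $x$. Let $y$ belong to $I_j$, and define $t'$ in the same way.

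*Case A: $I_i$ and $I_j$ can be chosen distinct and not consecutive.* By (P2),
$$s(x,y)\le(\rho_i-t+1)+(\rho_j-t'+1)+b+2.$$
Lemma 7, the triangle inequality and $K=b+7$ now give
$$d(x,y)\ge\rho_i+\rho_j+K-t-t'\ge s(x,y)+3.\tag{2}$$

*Case B: Case A fails, and we can choose $i=j$.* We may assume $x\ne y$. They are not both middle gaps, since they would then belong to $I_{i-1}$ and $I_{i+1}$. Hence $s(x,y)=|t-t'|\le d(x,y)$.

*Case C: neither case applies.* Then neither gap is a middle gap, and we may assume $j=i+1$. Let $p$ be the number of port legs between the two rainbows. By Lemma 6(a), $d(c_i,c_j)=\rho_i+p+\rho_j$. Therefore
$$d(x,y)\ge(\rho_i-t)+p+(\rho_j-t')\ge s(x,y).$$

This proves hypothesis 1.

For hypothesis 2, let $f,g$ be nonconsecutive chords of a region. That region has four chords $f,f',g,g'$ in this cyclic order. A region inside a rainbow borders at most two chords. So each of these four is either the outermost pair of a rainbow lying beyond it, or a pair of port legs.

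By (P1), there is a rainbow beyond each of the four chords. Moreover, every gap beyond one of them belongs to a rainbow beyond that chord. Thus gaps $x$ beyond $f$ and $y$ beyond $g$ belong to rainbows that are separated in both directions, by rainbows beyond $f'$ and $g'$. Case A applies, and (2) is the required inequality. ∎

## 5. Proof of Theorem 2

By Lemma 8 and Proposition 3, $H$ has an $\mathcal M$-linkage $\mathcal P$ such that every component of $H-V(\mathcal P)$ has at most four neighbours. The auxiliary graph is one cycle, and the paths of $\mathcal P$ are disjoint. So $\mathcal P$ together with all the special edges forms one cycle $C^*$ of $G^*$.

Contract the special edges, and let $C$ be the image of $C^*$ in $G$. The first curve added to $\Gamma$ becomes a noncontractible closed curve meeting $G$ only in vertices of $C$. A shortest such curve repeats no vertex, since at a repeated vertex it would split into two shorter closed curves, one of them noncontractible. Hence $|V(C)|\ge\mathrm{fw}(G)$. Every contracted edge lies on $C^*$, so $C$ is a cycle.

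No vertex outside $C$ was split. The components of $G-V(C)$ are therefore exactly those of $H-V(\mathcal P)$, and contraction does not increase their numbers of neighbours. Each has at most four neighbours on $C$.

Thus $G_n$ is not a counterexample for large $n$ in our subsequence. This contradiction proves Theorem 2, and with it Theorem 1. ∎
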